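# On the signature of a rough image

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons' extension theorem says that finitely many iterated integrals of a path control all the others. We study this question for the full 2D signature of Diehl, Ebrahimi-Fard, Harang and Tindel, and for its analogue over fields with $k\ge2$ parameters. Under Hölder bounds alone, no finite number of levels suffices once the exponent $\alpha$ is at most $1/2$. Our main result is that under square-root cancellation bounds, which random fields satisfy, finitely many levels control the whole signature if and only if $\alpha>(k-1)/(2k)$. For images the threshold is $1/4$. The extension is locally Lipschitz and decays factorially, uniformly over permutations. We use it to construct signatures of rough Gaussian fields and to prove an invariance principle for pixel noise. Finally, we show that a fractional Brownian sheet with Hurst indices above $1/4$, even a real-valued one, is almost surely determined by its signature.

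## 1. Introduction

Signatures serve as features of signals that are usually noisy. For paths, three facts make this possible.

**(i)** Chen's relation computes the signature over an interval from the signatures over its parts.

**(ii)** By Lyons' extension theorem [Ly], the first $\lfloor1/\alpha\rfloor$ levels of an $\alpha$-Hölder rough path have a unique $\alpha$-Hölder extension to all levels obeying Chen's relation. The extension is continuous in these data, and its $n$-th level is $O(C^n/(n!)^\alpha)$.

**(iii)** Fractional Brownian motion with Hurst index above $1/4$ has a signature [CQ], which in dimension at least two determines the sample path almost surely [LQ, BG].

For an image $X:[0,1]^2\to\mathbb R^d$ of class $\mathcal C^2$, Diehl, Ebrahimi-Fard, Harang and Tindel [DEHT] introduced the full 2D signature
$$
\langle\mathbf S(X),(w,\nu)\rangle=\int_{\substack{s_1<\dots<s_n\\ t_1<\dots<t_n}}\ \prod_{j=1}^n\partial_{12}X^{w_j}(s_j,t_{\nu(j)})\,ds\,dt,\tag{1.1}
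$$
indexed by a word $w$ and a permutation $\nu$. They proved a shuffle relation, and injectivity after two auxiliary components are added to $X$. They left open a Chen relation for (1.1), an extension theorem, and the study of random fields. These three questions are our subject.

Let us recall the closest work. Chouk and Gubinelli [CG] integrate functions of a sheet of regularity above $1/3$ by means of a finite list of iterated integrals. Hakiki and Tindel [HT] shorten the list when one direction has Young regularity. These lists yield a change of variables formula, rather than all the integrals (1.1). Two-parameter equations driven by a product of two rough paths are treated in [CCIT]. Lee [Le] proves an extension theorem for the surface signature, a different object built from Jacobian minors. Améndola, Riffo and Schmitz [ARS] obtain a Chen relation for (1.1) under diagonal concatenation.

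The new difficulty is geometric. An iterated integral is singular where its variables cluster, and for a path distinct clusters decouple. In the plane, a point can be close to one point in the first coordinate and to another in the second. Clusters therefore link up into arbitrarily long chains, and with three parameters into large cubic graphs. We encode these configurations by *diagrams*. Setting
$$
\alpha_k=\frac{k-1}{2k},
$$
we prove the following for fields on $[0,1]^k$.

**(i)** Diagram integrals satisfy a closed Chen relation. For every $\alpha>0$, those of bounded valence determine all the others (Theorem 2.4). When $\alpha\le1/2$ these data involve infinitely many levels, and no finite number of levels can replace them (Theorem 4.1).

**(ii)** If $\alpha>\alpha_k$, square-root cancellation bounds on finitely many levels imply the existence of the whole signature, its factorial decay and its local Lipschitz continuity. This is our main result (Theorem 3.6).

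**(iii)** The threshold $\alpha_k$ is sharp, and the number of levels needed diverges as $\alpha\downarrow\alpha_k$ (Theorem 4.1). For $k\ge3$ it has exact order $1/(\alpha-\alpha_k)$.

**(iv)** The cancellation bounds hold for fractional Brownian sheets, for isotropic fields such as Lévy's, and for independent pixels with finitely many moments (Theorems 5.2 and 5.3).

**(v)** Without auxiliary components, and for every $d\ge1$, the signature almost surely determines such a Gaussian field up to stretching. It determines a fractional Brownian sheet exactly (Theorem 6.3).

The sections are arranged as follows.

- **2.** Diagrams, Chen's relation and the extension in the valence.
- **3.** The finite extension theorem.
- **4.** Counterexamples from graphs of large girth.
- **5.** Gaussian fields and pixel noise.
- **6.** Recovery of the sample field.
- **7.** Remarks and open problems.

## 2. Diagrams and Chen's relation

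In this section we enlarge the index set of the signature until Chen's relation closes. We then derive a first extension theorem.

### 2.1. Fields and diagrams

Fix $k\ge2$ and $d\ge1$. A *field* is a continuous map $X:[0,1]^k\to\mathbb R^d$. Only its rectangular increments $\square X$ will matter, so we assume that $X$ vanishes whenever one coordinate is zero. We call $X$ *regular* if $\partial X:=\partial_1\cdots\partial_kX$ is a bounded function. The multilinear interpolation $X^{(M)}$ is the regular field with $\partial X^{(M)}=\square_UX/|U|$ on each dyadic cube $U$ of side $2^{-M}$.

**Definition 2.1.** A *diagram* $G$ consists of a finite set $E$ of *points*, a letter $w_e\in\{1,\dots,d\}$ for each point, and, for each direction $i\le k$, a partition of $E$ into linearly ordered *blocks*. We write $i(v)$ for the direction of a block $v$. The *level* of $G$ is $|G|=|E|$, and its *valence* is the size of its largest block. The *incidence graph* joins each point to the $k$ blocks containing it. Its connected components define the components of $G$.

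We identify diagrams that differ by a relabelling of the points. For $k=2$ they are special double posets, objects used for pattern counting in [DV].

Given a regular field and a function $f_v\in L^1([0,1]^{|v|})$ for each block, set
$$
X[G;f]=\int\prod_vf_v\big((r^e_{i(v)})_{e\in v}\big)\prod_{e\in E}\partial X^{w_e}(\mathbf r^e)\,d\mathbf r^e.\tag{2.1}
$$
This is multilinear in the $f_v$ and factorizes over components. If the $f_v$ are linear combinations of indicators of boxes, it is a polynomial in rectangular increments, and is then defined for every field.

For an interval $I$, let $\Delta_I^j=\{r\in I^j:r^1<\dots<r^j\}$. Given an interval $I_v\subset[0,1]$ for each block, we put
$$
\mathbb X^G(I)=X\big[G;(1_{\Delta^{|v|}_{I_v}})_v\big].\tag{2.2}
$$
The *signature* $\mathbf S(X)$ is the family of these numbers for diagrams with one block in each direction and all intervals equal to $[0,1]$. For $k=2$ this is (1.1).

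### 2.2. Chen's relation

**Lemma 2.2.** Let $I_v=[s,t]$ and $s\le u\le t$. Form $(G_j,I^j)$ by splitting $v$ into its first $j$ points, carrying $[s,u]$, and its remaining points, carrying $[u,t]$. Empty blocks are dropped. Then, for a regular field,
$$
\mathbb X^G(I)=\sum_{j=0}^{|v|}\mathbb X^{G_j}(I^j).\tag{2.3}
$$

*Proof.* Up to a null set, $\Delta^{|v|}_{[s,t]}$ is the disjoint union of the sets $\Delta^j_{[s,u]}\times\Delta^{|v|-j}_{[u,t]}$. ∎

**Definition 2.3.** Let $0<\alpha\le1$. An *$\alpha$-multiplicative functional* is a family of numbers $\mathbb X^G(I)$ that satisfies (2.3), factorizes over components, and obeys $|\mathbb X^G(I)|\le C_G\prod_v|I_v|^{\alpha|v|}$. It may be defined on all diagrams, on those of bounded valence, or on those of bounded level.

### 2.3. Extension in the valence

Our first extension result tensorizes the one-parameter construction, as is done for sewing maps in [CG]. We use the sewing lemma [FH, Lemma 4.2] in the following form. Suppose $\Xi_{st}$ takes values in a Banach space, $\|\Xi_{st}\|=O(|t-s|^\alpha)$, and $\|\Xi_{st}-\Xi_{su}-\Xi_{ut}\|=O(|t-s|^\theta)$ with $\theta>1$. Then there is an additive $\mathcal I$ with $\|\mathcal I_{st}-\Xi_{st}\|=O(|t-s|^\theta)$.

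Fix an integer $N\ge1$ and write
$$
|\mathbb X|_{\alpha,n}=\sup_{\substack{|G|=n,\ I\\ \text{valence}\le N}}\frac{|\mathbb X^G(I)|}{\prod_v|I_v|^{\alpha|v|}},\qquad\Omega_\alpha(G,I)=\prod_v\frac{|I_v|^{\alpha|v|}}{(|v|!)^\alpha}.
$$

**Theorem 2.4.** Let $(N+1)\alpha>1$. Every $\alpha$-multiplicative functional on diagrams of valence at most $N$ has a unique $\alpha$-multiplicative extension to all diagrams. For two such functionals and $|G|=n$,
$$
|\mathbb X^G(I)-\mathbb Y^G(I)|\le C^n\,|\mathbb X-\mathbb Y|_{\alpha,n}\,\Omega_\alpha(G,I),\qquad C=C(k,\alpha,N).\tag{2.4}
$$

*Proof. Step 1: a universal path.* Consider noncommuting symbols $x^j_I$ of degree $j\in\{1,\dots,N\}$ and weight $|I|^{\alpha j}$. Put $x^0_I=1$, and $x_I^j=0$ if $j\ge1$ and $|I|=0$. Take the weighted $\ell^1$ space on monomials of degree $n$. Let $\mathcal A_n$ be its quotient by the closed span of the two-sided multiples of the relations
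$$
x^j_{[s,t]}=\sum_{l=0}^jx^l_{[s,u]}x^{j-l}_{[u,t]}.\tag{2.5}
$$
The products $\mathcal A_n\times\mathcal A_m\to\mathcal A_{n+m}$ are contractive.

For $n>N$ we construct $x^n_I\in\mathcal A_n$ by induction. Let $\Xi_{st}=\sum_{0<j<n}x^j_{[0,s]}x^{n-j}_{[s,t]}$. By (2.5) in lower degrees,
$$
\Xi_{st}-\Xi_{su}-\Xi_{ut}=-\sum_{0<j<n}x^j_{[s,u]}x^{n-j}_{[u,t]}=O(|t-s|^{\alpha n}).
$$
Hence $x^n_{[s,t]}=\mathcal I_{st}-\Xi_{st}$ satisfies (2.5), and $a_n=\sup_I\|x^n_I\|/|I|^{\alpha n}$ is finite.

*Step 2: factorial decay.* Halving $I$ in (2.5) gives $2^{\alpha n}a_n\le\sum_{j=0}^na_ja_{n-j}$. For $n>N$ this implies $a_n\le c\sum_{0<j<n}a_ja_{n-j}$. By comparison with the Catalan numbers, $F(z)=\sum a_nz^n$ is finite at some $z_0>0$. Also $F(2^\alpha z)\le F(z)^2$, so that
$$
a_n\le F(z_0)^{2^m}(2^{\alpha m}z_0)^{-n}\quad\text{for every }m\ge0.
$$
Choosing $n\le2^m<2n$, we obtain $a_n\le C^n/(n!)^\alpha$.

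*Step 3: existence.* Fix any $G$ of level $n$. A monomial of degree $|v|$ prescribes a splitting of $v$ into consecutive pieces of size at most $N$, each with an interval. Given one monomial for each block, evaluate $\mathbb X$ on the split diagram. By (2.3), this defines a multilinear form $\Lambda_G$ on $\prod_v\mathcal A_{|v|}$. It depends linearly on the data of level $n$, and its norm is at most $|\mathbb X|_{\alpha,n}$.

Set $\mathbb X^G(I)=\Lambda_G((x^{|v|}_{I_v})_v)$. Inserting a product in the slot $v$ amounts to splitting $v$, and $\Lambda_G$ factorizes over components. Both facts hold on monomials, hence everywhere by continuity. Now (2.5) gives (2.3), and Step 2 gives (2.4).

*Step 4: uniqueness.* At a fixed level, use descending induction on the number of blocks. If $G$ has a block $v$ with $|v|>N$, the difference of two extensions is additive in $I_v$, by (2.3) and the induction hypothesis. It is also $O(|I_v|^{\alpha|v|})$ with $\alpha|v|>1$, so it vanishes. ∎

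For $\alpha>1/2$ we may take $N=1$, and the increments of $X$ determine everything. For $\alpha\le1/2$ the data include chains and cycles of every length.

## 3. The finite extension theorem

We now replace these infinitely many levels by finitely many. The price is a quantitative cancellation property, which we describe first.

### 3.1. Atoms and square-root cancellation

For a dyadic interval $I$, let $I_-$ and $I_+$ be its halves, and let $D_q(I)$ be its partition into $2^q$ equal intervals. Write $[f,g]=f\otimes g-g\otimes f$.

**Definition 3.1.** The *atoms* are the following functions of one, two and three variables, where $I$ is dyadic and $p,q\ge0$:
$$
1_I,\qquad A_{I,q}=\sum_{J\in D_q(I)}[1_{J_-},1_{J_+}],\qquad B_{I,p,q}=\sum_{J\in D_p(I)}b_{J,q}.
$$
Here
$$
b_{J,0}=(1_{J_-}-1_{J_+})\otimes A_{J,0},\qquad b_{J,q}=1_{J_-}\otimes A_{J_+,q-1}-1_{J_+}\otimes A_{J_-,q-1}\quad(q\ge1).
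$$
An atom $f$ of $j$ variables has *weight*
$$
\omega_\alpha(f)=|I|^{\alpha j}\,2^{(\frac12-3\alpha)p+(\frac12-2\alpha)q},
$$
where absent parameters are set to zero. Weights are multiplied over tensor products.

An *atomic diagram* $\mathcal G=(G;f)$ has an atom at each block, and $\omega_\alpha(\mathcal G)=\prod_v\omega_\alpha(f_v)$. For fields $X,Y$ we define
$$
\|X\|_{\alpha,L}=\sup_{1\le|\mathcal G|\le L}\left(\frac{|X[\mathcal G]|}{\omega_\alpha(\mathcal G)}\right)^{1/|\mathcal G|},\qquad\rho_{\alpha,L}(X,Y)=\sup_{1\le|\mathcal G|\le L}\frac{|X[\mathcal G]-Y[\mathcal G]|}{\omega_\alpha(\mathcal G)}.
$$

At level one this is the rectangular Hölder norm on dyadic boxes. The atom $A_{I,q}$ is twice the Lévy area created by one dyadic refinement, and $B_{I,p,q}$ plays a similar role in degree three. Up to constants, the weight is the bound given by the triangle inequality, with the number of terms replaced by its square root. The next lemma makes this precise.

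**Lemma 3.2.**

**(i)** *Cutting a pair.* $A_{I,q}$ is a signed sum of products $1_J\otimes1_{J'}$ of total weight at most $2^{1+q/2}\omega_\alpha(A_{I,q})$.

**(ii)** *Detaching a triple.* $B_{I,p,q}$ is a signed sum of products $1_J\otimes A_{J',q'}$, with $q'\le q$ and $|J'|\le2^{-p}$, of total weight at most $2^{1+p/2}\omega_\alpha(B_{I,p,q})$.

*Proof.* In (i) there are $2^{q+1}$ terms, each of weight at most $(2^{-q}|I|)^{2\alpha}$. In (ii) there are $2^{p+1}$ terms, each of weight at most $(2^{-p}|I|)^{3\alpha}2^{(1/2-2\alpha)q}$. ∎

### 3.2. From small diagrams to large ones

For $\varepsilon>0$, the *reduced weight* of an atom is $\omega_*(f)=|I|^{\alpha j}2^{-\varepsilon(p+q)}$. Put
$$
[X,Y]_n=\sup_{|\mathcal G|=n}\frac{|X[\mathcal G]-Y[\mathcal G]|}{\omega_*(\mathcal G)},\qquad[X]_n=[X,0]_n.
$$
When $\alpha_k<\alpha\le1/2$, we choose
$$
\varepsilon=\alpha-\alpha_k,\qquad R=\Big\lceil\frac1{2\varepsilon}\Big\rceil,\qquad L=\begin{cases}2^{R+2},&k=2,\\2R,&k\ge3.\end{cases}\tag{3.1}
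$$
The following estimate is the heart of the paper. Its proof breaks a large diagram into small ones, and pays for the breaks with the cancellation that remains.

**Proposition 3.3.** With the choices (3.1) and $K=\max(1,\|X\|_{\alpha,L},\|Y\|_{\alpha,L})$, we have for every $n\ge1$
$$
[X]_n\le(2^k\|X\|_{\alpha,L})^n,\qquad[X,Y]_n\le n(2^kK)^n\rho_{\alpha,L}(X,Y).
$$

*Proof.* Fix $\mathcal G$ of level $n$, and put $P=\sum_vp_v$ and $Q=\sum_vq_v$. Each operation of Lemma 3.2 replaces $\mathcal G$ by a signed sum of atomic diagrams that share one underlying diagram. We say that the operation *costs* $q/2$ or $p/2$. Each operation creates a block, so at most $kn$ are possible. Operations of total cost $c$ therefore multiply the total weight by at most $2^{kn+c}$.

*Step 1 for $k=2$.* Imagine first that every triple is detached. The incidence graph then has maximal degree two. Its components are cycles, and paths whose two ends are singleton blocks. Each triple has produced exactly one such end. On each path whose two ends both come from triples, select one with the smaller value of $p$. We actually detach only the selected triples, at a cost of at most $P/4$.

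Every component of the resulting incidence graph has at most one cycle. To see this, orient the cycles of the fully detached graph cyclically. Orient each path towards the end that is to be reattached, or arbitrarily if there is none. Every node has out-degree at most one, and the ends to be reattached have out-degree zero. Reattaching merges such an end with another node, so out-degrees remain at most one. Thus no component has more edges than nodes.

Adding the cost to the exponent of $2$ in $\omega_\alpha(\mathcal G)$ gives at most
$$
(\tfrac34-3\alpha)P+(\tfrac12-2\alpha)Q=-3\varepsilon P-2\varepsilon Q.
$$

*Step 1 for $k\ge3$.* Detach all triples. Keep two directions with the largest sums of the $q_v$, and cut all pairs in the other directions. Apart from singleton blocks, the components are now paths and cycles. The cost is at most $P/2+(1-2/k)Q/2$. Since $\alpha_k\ge1/3$, the exponent becomes at most
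$$
(1-3\alpha)P+(1-\tfrac1k-2\alpha)Q\le-3\varepsilon P-2\varepsilon Q.
$$

*Step 2.* We use Baker's layering argument [Ba]. Root each component at a point. Say that points at distance $2j$ from the root, and blocks at distance $2j+1$, lie in layer $j$. Breaking all remaining blocks into singletons would cost at most $(P+Q)/2$. Hence, for some residue $j_0$, breaking those in layers $j\equiv j_0\pmod R$ costs at most
$$
\frac{P+Q}{2R}\le\varepsilon(P+Q).
$$
We do so. The points of each new component lie in at most $R$ consecutive layers.

For $k\ge3$, each layer of an old component has at most two points. A new component therefore has at most $2R$ points.

For $k=2$, take a breadth-first spanning tree of an old component. The root has at most four descendants among the points of the next layer, and every other point has at most two. Removing the broken blocks thus leaves subtrees with fewer than $2^{R+1}$ points each. By Step 1 there is at most one edge outside the tree, and it joins at most two subtrees. In both cases, all new components have level at most $L$.

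*Step 3.* We have obtained an identity $X[\mathcal G]=\sum_a\pm X[\mathcal G_a]$, valid for every field. All components of each $\mathcal G_a$ have level at most $L$, and
$$
\sum_a\omega_\alpha(\mathcal G_a)\le2^{kn}\,2^{-\varepsilon(P+Q)}\prod_v|I_v|^{\alpha|v|}=2^{kn}\omega_*(\mathcal G).
$$
Factorization gives $|X[\mathcal G_a]|\le\|X\|_{\alpha,L}^n\,\omega_\alpha(\mathcal G_a)$, which proves the first bound. For the second, telescope the product over the at most $n$ components of $\mathcal G_a$. ∎

### 3.3. From atoms to iterated integrals

In this subsection we only assume $0<\eta<\varepsilon$ and $1/4+\varepsilon\le\alpha\le1/2$.

A dyadic step function $f$ of at most three variables can be written as a finite sum $\sum c_ag_a$, where each $g_a$ is a tensor product of atoms with permuted variables. Let $\|f\|_*$ be the infimum of $\sum|c_a|\omega_*(g_a)$ over these representations. This seminorm is submultiplicative under tensor products. By multilinearity, for $G$ of level $n$ and valence at most three,
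$$
|X[G;f]-Y[G;f]|\le[X,Y]_n\prod_v\|f_v\|_*.\tag{3.2}
$$
Let $\mathsf P_M$ denote averaging over dyadic intervals of length $2^{-M}$, and put $\sigma^{M,j}_I=\mathsf P_M^{\otimes j}1_{\Delta^j_I}$.

**Lemma 3.4.** For every interval $I\subset[0,1]$, $1\le j\le3$ and $M'\ge M$,
$$
\|\sigma^{M,j}_I\|_*\le C|I|^{\alpha j},\qquad\|\sigma^{M',j}_I-\sigma^{M,j}_I\|_*\le C2^{-\eta M}|I|^{(\alpha-\eta)j}.
$$

*Proof.* We work modulo tensors of degree four. The series $\sigma^M_I=\sum_j\sigma_I^{M,j}$ is multiplicative over adjacent intervals.

Suppose first that $I$ is dyadic and contained in a dyadic interval $J$ of length $2^{-M}$. Then $\sigma^M_I=\exp(2^M|I|\,1_J)$, and the exponent has seminorm at most $|I|^\alpha$.

Suppose next that $I$ is dyadic of length $2^{l-M}$, with $l\ge0$. Apply the identity
$$
\log(e^xe^y)=x+y+\tfrac12[x,y]+\tfrac1{12}[x-y,[x,y]]
$$
to the two halves of $I$. Induction on $l$ gives
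$$
\log\sigma^M_I=1_I+\frac12\sum_{q<l}A_{I,q}+\sum_{p+q<l}c_q\,(B_{I,p,q}-B'_{I,p,q}).
$$
Here $c_0=1/12$, $c_q=1/4$ for $q\ge1$, and $B'$ is $B$ with its first tensor factor moved to the last place. The part of degree $j$ has seminorm at most $C|I|^{\alpha j}$. Passing from $M$ to $M'$ changes it by at most
$$
C|I|^{\alpha j}\sum_{p+q\ge l}2^{-\varepsilon(p+q)}\le C|I|^{\alpha j}(2^M|I|)^{-\eta}.
$$
Exponentiation gives both claims for these intervals. For shorter dyadic intervals, the second claim follows from the first.

An interval with dyadic endpoints is a union of dyadic intervals $I_a$, at most two of each length. Hence $\sum_a|I_a|^\beta\le C_\beta|I|^\beta$ for $\beta>0$. Expand the product of the $\sigma^M_{I_a}$, and telescope for the difference. Each term has at most three nontrivial factors, so both claims follow with $\beta=\alpha$ and $\beta=\alpha-\eta$. General intervals are reached by continuity, since for fixed $M'$ all these tensors lie in a finite-dimensional space. ∎

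Write $\mathbb X_M$ for the functional (2.2) of $X^{(M)}$. We call $X$ *admissible* if, for some $\alpha$ and $\varepsilon$ as above, $[X]_n<\infty$ for every $n$.

**Proposition 3.5.** Let $X,Y$ be admissible with the same $\alpha,\varepsilon$. Then $\mathbb X_M$ converges to an $\alpha$-multiplicative functional $\mathbb X$, which agrees with (2.2) when $X$ is regular. For $|G|=n$,
$$
|\mathbb X^G(I)-\mathbb Y^G(I)|\le C^n[X,Y]_n\,\Omega_\alpha(G,I),
$$
$$
|\mathbb X^G(I)-\mathbb X^G_M(I)|\le C^n[X]_n\,2^{-\eta M}\,\Omega_{\alpha-\eta}(G,I).
$$
The first bound also holds for $\mathbb X_M-\mathbb Y_M$, uniformly in $M$.

*Proof.* We have $\mathbb X_M^G(I)=X[G;(\sigma^{M,|v|}_{I_v})_v]$. Take $N=3$. Then (3.2) and Lemma 3.4, with a telescoping sum over the blocks, give
$$
|\mathbb X_M-\mathbb Y_M|_{\alpha,n}\le C^n[X,Y]_n,\qquad|\mathbb X_{M'}-\mathbb X_M|_{\alpha-\eta,n}\le C^n[X]_n2^{-\eta M}.
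$$
Theorem 2.4 applies with both exponents, since $\alpha-\eta>1/4$. By its uniqueness statement, $\mathbb X_M$ is the extension of its own restriction. Thus (2.4) carries these bounds to all diagrams, and we pass to the limit. If $X$ is regular, then $\partial X^{(M)}\to\partial X$ in $L^1$, which identifies the limit. ∎

Propositions 3.3 and 3.5 together prove our main result.

**Theorem 3.6 (Finite extension).** Let $\alpha_k<\alpha\le1/2$, and let $L$ be given by (3.1). If $\|X\|_{\alpha,L}<\infty$, then the limits $\mathbb X^G(I)=\lim_M\mathbb X_M^G(I)$ exist at every level and form an $\alpha$-multiplicative functional. For $|G|=n$ and $0<\eta<\alpha-\alpha_k$, the following hold with $C=C(k,\alpha,\eta)$.

**(i)** *Factorial decay:*
$$|\mathbb X^G(I)|\le(C\|X\|_{\alpha,L})^n\,\Omega_\alpha(G,I).$$

**(ii)** *Rate of approximation:*
$$|\mathbb X^G(I)-\mathbb X_M^G(I)|\le2^{-\eta M}(C\|X\|_{\alpha,L})^n\,\Omega_{\alpha-\eta}(G,I).$$

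**(iii)** *Local Lipschitz continuity:* if $K\ge\max(1,\|X\|_{\alpha,L},\|Y\|_{\alpha,L})$, then
$$|\mathbb X^G(I)-\mathbb Y^G(I)|\le(CK)^n\rho_{\alpha,L}(X,Y)\,\Omega_\alpha(G,I).$$

In particular, for an image and $\alpha>1/4$,
$$
|\langle\mathbf S(X),(w,\nu)\rangle|\le\frac{(C\|X\|_{\alpha,L})^n}{(n!)^{2\alpha}}
$$
for all words $w$ of length $n$ and all $n!$ permutations $\nu$. The shuffle relation of [DEHT] passes to the limit.

## 4. Sharpness of the thresholds

A single family of examples shows that neither the cancellation hypothesis nor the condition $\alpha>\alpha_k$ can be removed. It places the classical pure area rough path (see [FH, Chapter 2]) on each edge of a graph without short cycles.

**Theorem 4.1.** Let $k\ge2$ and $L\ge1$. There are smooth real-valued fields $Z_\lambda$ with the following properties as $\lambda\to\infty$.

**(i)** Their diagram integrals converge, in the $\beta$-Hölder norm of each diagram and for every $\beta<1/2$, to a $\frac12$-multiplicative functional. This functional vanishes on levels $1,\dots,L$, but one of its signature coefficients equals $1$.

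**(ii)** $\|Z_\lambda\|_{\alpha,L}\to0$ for every $\alpha\in(0,1/2]$ with $2kL(\alpha-\alpha_k)<1$.

*Proof.* The free product of $k$ groups of order two is residually finite. It therefore has a finite quotient $\Pi$, generated by involutions $\tau_1,\dots,\tau_k$, in which no nonempty reduced word of length at most $\max(L,2)$ is trivial. The alternating words $1,\tau_1,\tau_1\tau_2,\dots$ show that $|\Pi|>L$. We call $\{x,x\tau_i\}$ an *$i$-link*.

Order each link as $(x,y)$, and give it a smooth function $\chi$ with $\int\chi^2=2$. Choose these functions with supports in pairwise disjoint closed subintervals of $(0,1)$. For an $i$-link, put
$$
a^i_x(r)=\lambda^{-1/2}\chi(r)\cos\lambda r,\qquad a^i_y(r)=\lambda^{-1/2}\chi(r)\sin\lambda r.
$$
Define $Z_\lambda(\mathbf r)=\sum_{x\in\Pi}\prod_{i=1}^ka^i_x(r_i)$. Then
$$
Z_\lambda[G;f]=\sum_{\varphi:E\to\Pi}\ \prod_v\langle f_v,\varphi\rangle,\qquad\langle f_v,\varphi\rangle=\int f_v\prod_{e\in v}da^{i(v)}_{\varphi(e)}.\tag{4.1}
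$$
For $\lambda\ge1$ and $0\le b\le1$ we have
$$
|a^i_x(t)-a^i_x(s)|\le C\lambda^{b-1/2}|t-s|^b.\tag{4.2}
$$

*Proof of (i).* By (4.2), the first two iterated integrals of the path $a^i\in\mathbb R^\Pi$ over $I$ are $O(|I|^{1/2})$ and $O(|I|)$, uniformly in $\lambda$. The first tends to zero. By the Riemann–Lebesgue lemma, the second tends to $\sum\frac12(\int_I\chi^2)[e_x,e_y]$, summed over the $i$-links.

By interpolation and Lyons' theorem, all levels converge in $\beta$-Hölder norm. The limit is the $\frac12$-Hölder rough path with signature
$$
\prod_{i\text{-links}}\exp\Big(\tfrac12\big(\textstyle\int_I\chi^2\big)[e_x,e_y]\Big),\tag{4.3}
$$
where the factors follow the order of the supports. In view of (4.1), the diagram integrals converge as claimed.

In every word of (4.3), the two letters of an $i$-link occur equally often. A map $\varphi$ can therefore contribute to the limit only if $|\varphi^{-1}(x)|=|\varphi^{-1}(x\tau_i)|$ for all $x$ and $i$. Then all fibres have the same size, and $|\Pi|$ divides $|E|$. In particular, levels $1,\dots,L$ vanish.

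Now take $E=\Pi$, with a single block in direction $i$ that lists the ordered $i$-links in the order of their supports. A contributing $\varphi$ is a bijection, and by (4.3) it maps each link to itself. Each point is the intersection of its $1$-link and its $2$-link, so $\varphi$ is the identity. Its contribution is $1$.

*Proof of (ii).* Fix an atomic diagram of level $n\le L$ and a map $\varphi$. Call a block $v$ *resonant* if $|v|\ge2$ and $\varphi$ maps its last two points onto an $i(v)$-link. Let $\kappa_v=1$ in that case, and $\kappa_v=0$ otherwise. We claim that
$$
|\langle f_v,\varphi\rangle|\le C\lambda^{(\alpha-1/2)|v|+\kappa_v/2}\,\omega_\alpha(f_v).\tag{4.4}
$$
For a singleton, this is (4.2) with $b=\alpha$.

For a pair $A_{I,q}$, the bound holds with an extra factor $|I|^{1/2}$. In the resonant case, apply (4.2) with $b=\alpha+1/4$ to each of the $2^q$ commutators. In the other case, either the two letters coincide and the value is zero, or their supports are at distance at least some $c>0$. The value then vanishes unless $2^{-q}|I|\ge c$, in which case it is $O(\lambda^{-1})$ while $|I|^{1/2}\omega_\alpha(A_{I,q})$ is bounded below.

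For a triple, use Lemma 3.2(ii). The extra factor $|J'|^{1/2}\le2^{-p/2}$ absorbs the loss $2^{p/2}$. This proves (4.4).

Join the last two points of each resonant block by an edge labelled with its direction. Edges that meet have different labels. A cycle would thus give a trivial reduced word of length at most $L$. So these edges form a forest, and $\sum_v\kappa_v\le n-1$. Since $\sum_v|v|=kn$, we conclude that
$$
\frac{|Z_\lambda[\mathcal G]|}{\omega_\alpha(\mathcal G)}\le C\lambda^{(\alpha-1/2)kn+(n-1)/2}=C\lambda^{kn(\alpha-\alpha_k)-1/2}.
$$
The constant is uniform over atomic diagrams of level at most $L$, and the exponent is negative. ∎

**Remark 4.2.** By (i), for $\alpha\le1/2$ and any $L$, the zero functional on levels $1,\dots,L$ has two $\alpha$-multiplicative extensions with different signatures. The literal analogue of Lyons' theorem therefore holds exactly when $\alpha>1/2$.

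By (ii), Theorem 3.6 fails for every $L$ when $\alpha\le\alpha_k$. Above the threshold it requires $L\ge1/(2k(\alpha-\alpha_k))$. For $k\ge3$ this matches (3.1) up to a factor depending only on $k$.

## 5. Signatures of random fields

In this section we verify the cancellation bounds for two families of random fields.

### 5.1. Gaussian fields

For a step function $F$ on $[0,1]^k$, let $X^1[F]=\int F\,\partial X^1$, understood as a linear combination of rectangular increments.

**Hypothesis 5.1.** The field $X$ is centred Gaussian with independent, identically distributed components, and
$$
\mathbb E\,X^1[F]^2=\int_{\mathbb R^k}|\hat F(\xi)|^2\psi(\xi)\,d\xi.
$$
The density $\psi$ is even in each variable. For some $H\in(1/4,1/2]$ and $a\in[0,1)$,
$$
0\le\psi(\xi)\le C\prod_im(\xi_i),\qquad m(t)=|t|^{1-2H}+|t|^{-a}.
$$

A fractional Brownian sheet with indices $H_i>1/4$ has $\psi=c\prod|\xi_i|^{1-2H_i}$, and we may take $H=\min(H_1,\dots,H_k,1/2)$. Product structure is not required. Lévy's fractional Brownian field of index $h$ in the plane has
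$$
\psi=c\,\xi_1^2\xi_2^2|\xi|^{-2h-2}\le C|\xi_1\xi_2|^{1-h}.
$$
It qualifies for $h>1/2$, with $H=h/2$. So do planar Matérn fields of smoothness above $1/2$.

**Theorem 5.2.** Assume Hypothesis 5.1 and let $1/4<\alpha<H$. For every $L$, the variable $\|X\|_{\alpha,L}$ has Gaussian tails. Consequently $X$ is almost surely admissible, and $\mathbf S(X)=\lim_M\mathbf S(X^{(M)})$ exists. If $\alpha>\alpha_k$, as is always the case for images, all conclusions of Theorem 3.6 hold almost surely.

*Proof. Step 1: norms of atoms.* For a step function $f$ supported in $[0,1]$, possibly Hilbert-valued, put $\|f\|^2=\int|\hat f|^2m$. If $H=1/2$, this is equivalent to $\|f\|_{L^2}^2$. If $H<1/2$, it is equivalent to
$$
\iint_{\mathbb R^2}|f(x)-f(y)|^2|x-y|^{2H-2}\,dx\,dy.
$$
Indeed, the term $|t|^{-a}$ contributes at most $C\|f\|_{L^2}^2$, which this integral dominates. Hence $\|1_I\|\le C|I|^H$. For functions with disjoint supports we also have
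$$
\Big\|\sum_Jf_J\Big\|^2\le C\sum_J\|f_J\|^2,\tag{5.1}
$$
because at most two of the differences $f_J(x)-f_J(y)$ are nonzero. Applying (5.1) in the first variable, we find that every atom has Hilbert tensor norm $\|f\|\le C\omega_H(f)$.

We also need a bound on partial traces:
$$
\Big\|\int|\hat B_{I,p,q}(t,-t,\cdot)|\,m(t)\,dt\Big\|_{L^2(m)}\le C\omega_H(B_{I,p,q}).\tag{5.2}
$$
The atom $B_{I,p,q}$ is the difference of two sums of the form $\sum_{J\in D_p(I)}h_J\otimes A_J$. In each sum, the pairs $(h_J,A_J)$ are translates of one pair $(h,A)$, and have all variables supported in $J$. By Minkowski's inequality, (5.1) in the last variable, and Cauchy–Schwarz, such a sum contributes at most
$$
C2^{p/2}\int|\hat h(t)|\,\|\hat A(-t,\cdot)\|_{L^2(m)}\,m(t)\,dt\le C2^{p/2}\|h\|\,\|A\|\le C\omega_H(B_{I,p,q}).
$$
This proves (5.2). By antisymmetry, the same bound holds for the first and third variables.

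*Step 2: second moments.* By Wick's formula, $\mathbb EX[\mathcal G]^2$ is a sum over letter-preserving pairings of the points of two copies of $\mathcal G$. A pairing contributes
$$
\int\prod_v\hat f_v\big((\xi^e_{i(v)})_{e\in v}\big)\prod_{\{e,e'\}}\psi(\xi^e)\,d\xi^e,\qquad\xi^{e'}=-\xi^e.
$$
If the last two points of some block are paired together, the integrand is odd in one scalar variable. The term then vanishes.

Otherwise, take absolute values and bound $\psi$ by the product of the weights $m$. A scalar variable that occurs twice in one atom is integrated out by (5.2). Every remaining variable occurs in exactly two factors. Repeated use of Cauchy–Schwarz bounds the integral by the product of the $L^2$ norms of these factors. Thus $\|X[\mathcal G]\|_{L^2}\le C_n\omega_H(\mathcal G)$ at level $n$.

*Step 3: suprema.* Hypercontractivity gives $\|X[\mathcal G]\|_{L^r}\le C_nr^{n/2}\omega_H(\mathcal G)$ for $r\ge2$. For each atom, $\omega_H/\omega_\alpha\le(2^{-p-q}|I|)^{H-\alpha}$. Hence
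$$
\sum_{|\mathcal G|=n}\Big(\frac{\omega_H(\mathcal G)}{\omega_\alpha(\mathcal G)}\Big)^r\le C_n\qquad\text{for all }r\ge\frac2{H-\alpha}.\tag{5.3}
$$
The supremum of $|X[\mathcal G]|/\omega_\alpha(\mathcal G)$ over level $n$ therefore has $L^r$ norm $O(r^{n/2})$. Its $n$-th root has Gaussian tails. Finally, $\omega_\alpha\le\omega_*$ for $\varepsilon=\alpha-1/4$, which gives admissibility. ∎

### 5.2. Pixel noise

Theorem 3.6 allows finitely many moments to control polynomials of every degree. Let $Y_M$ be the regular field with $\partial Y_M^j=2^{kM/2}\zeta^j_U$ on each dyadic cube $U$ of side $2^{-M}$. The $\zeta_U^j$ are independent copies of a centred variable $\zeta$ of variance one.

**Theorem 5.3.** There is $r_k<\infty$ such that, if $\mathbb E|\zeta|^{r_k}<\infty$, then $\mathbf S(Y_M)$ converges in law to the signature of the Brownian sheet, jointly at all levels.

*Proof.* Fix $\alpha\in(\alpha_k,1/2)$, the level $L$ of (3.1), and an even $r\ge2/(\frac12-\alpha)$. Put $r_k=rL$.

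Expand each averaged atom $\mathsf P_M^{\otimes j}f$ in the orthonormal basis of normalized indicators of grid cells. Its coefficients have $\ell^2$ norm at most $C\omega_{1/2}(f)$. Averaging either annihilates a triple or leaves it unchanged. By disjointness of supports and Cauchy–Schwarz, its partial traces obey the same bound.

For $|\mathcal G|\le L$, expand $\mathbb EY_M[\mathcal G]^r$ in cumulants. This gives a sum over partitions, without singletons, of the points of $r$ copies of $\mathcal G$. Points in the same part share their grid indices. A term vanishes if the last two points of a block lie in one part. Otherwise, an index confined to one atom produces a partial trace, and every other index occurs in at least two atoms. Cauchy–Schwarz for counting measure yields
$$
\mathbb EY_M[\mathcal G]^r\le C\omega_{1/2}(\mathcal G)^r.
$$
By (5.3), the variables $\|Y_M\|_{\alpha,L}$ are tight.

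By Theorem 3.6(ii), each coordinate of $\mathbf S(Y_M)-\mathbf S(Y_M^{(M')})$ tends to zero in probability as $M'\to\infty$, uniformly in $M$. The same holds for the Brownian sheet. For fixed $M'$, the coordinates of $\mathbf S(Y_M^{(M')})$ are polynomials in finitely many increments, to which the central limit theorem applies. ∎

## 6. The signature determines the sample field

We recover the field one direction at a time, using the following consequence of [BGLY, Lemma 4.6].

> If two weakly geometric rough paths in a finite-dimensional space have injective underlying paths, the same starting point and the same signature, then the underlying paths differ by an increasing homeomorphism of $[0,1]$.

The device of lifting a path of iterated integrals to a new rough path also comes from [BGLY].

Let $X$ be admissible and $\mathbf s\in[0,1]^j$, with $0\le j\le k$. Denote by $\Gamma_X(\mathbf s)$ the family of all $\mathbb X^G(I)$ of the following kind. Each direction $i\le j$ has two blocks, possibly empty, carrying $[0,s_i]$ and $[s_i,1]$. Every other direction has one block, carrying $[0,1]$. Thus $\Gamma_X(\emptyset)=\mathbf S(X)$, while for $j=k$ the family contains $X(\mathbf s)$.

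Define $\gamma_{X,i}(s)$ in the same way, with only direction $i$ split. A superscript $N$ restricts either family to levels at most $N$. By (2.3), $\gamma^N_{X,j}(s_j)$ is a fixed linear function of $\Gamma^N_X(s_1,\dots,s_j)$.

**Lemma 6.1.** For $\mathbf s\in[0,1]^{j-1}$, the path $u\mapsto\Gamma^N_X(\mathbf s,u)$ has a weakly geometric rough path lift. Its starting point and signature are linear functions of $\Gamma_X(\mathbf s)$, and these functions depend on neither $X$ nor $\mathbf s$.

*Proof.* At $u=0$, each coordinate is zero or a coordinate of $\Gamma_X(\mathbf s)$.

Suppose that $X$ is regular. A coordinate of $\Gamma_X(\mathbf s)$ is the total mass of the signed measure $\mu$ whose density is the integrand in (2.1). Number its points along the block of direction $j$. The associated coordinates of $\Gamma_X(\mathbf s,u)$ are differences of constants and of functions $u\mapsto\mu(r^l_j\le u)$. An $n$-fold iterated integral of such functions over $[u,u']$ equals
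$$
(\mu_1\otimes\dots\otimes\mu_n)(u<\theta_1<\dots<\theta_n<u'),
$$
where $\theta_a$ is the distinguished variable of $\mu_a$.

Partition the domain according to the order of all coordinates in each direction, and to their positions relative to $s_i$ in direction $i<j$ and to $u,u'$ in direction $j$. This writes the iterated integral as a finite sum of terms $\mathbb X^G(I)$, with a list of diagrams independent of $X,\mathbf s,u,u'$. Each term has a block of at least $n$ points carrying $[u,u']$. When $[u,u']=[0,1]$, each term is zero or a coordinate of $\Gamma_X(\mathbf s)$.

Apply this to $X^{(M)}$. By Proposition 3.5, the iterated integrals converge and are bounded by $C_n|u'-u|^{\alpha n}$. Their limits satisfy the Chen and shuffle relations. They therefore form a weakly geometric rough path together with its Lyons extension. ∎

As in [DEHT], a *stretching* acts separately on the coordinates. Here it means a map $\phi=(\phi_1,\dots,\phi_k)$ whose entries are increasing homeomorphisms of $[0,1]$.

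**Proposition 6.2.** Let $X,Y$ be admissible. Suppose that for some $N$ all the paths $\gamma^N_{X,i}$ and $\gamma^N_{Y,i}$ are injective. If $\mathbf S(X)=\mathbf S(Y)$, then $Y=X\circ\phi$ for a stretching $\phi$.

*Proof.* We construct $\phi_1,\dots,\phi_j$ by induction so that $\Gamma_Y(\mathbf s)=\Gamma_X(\phi(\mathbf s))$ on $[0,1]^j$. The case $j=0$ is the hypothesis.

Assume the claim for $j-1$. Fix $\mathbf s\in[0,1]^{j-1}$ and $N'\ge N$. The paths $\Gamma_Y^{N'}(\mathbf s,\cdot)$ and $\Gamma_X^{N'}(\phi(\mathbf s),\cdot)$ project onto $\gamma^N_{Y,j}$ and $\gamma^N_{X,j}$, so they are injective. By Lemma 6.1 they have the same starting point and signature. They therefore differ by an increasing homeomorphism $\phi_j$.

Projection gives $\gamma^N_{Y,j}=\gamma^N_{X,j}\circ\phi_j$. By injectivity, $\phi_j$ depends on neither $\mathbf s$ nor $N'$. This completes the induction, and the case $j=k$ gives $Y=X\circ\phi$. ∎

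**Theorem 6.3.** Assume Hypothesis 5.1, with $\psi>0$ almost everywhere and any $d\ge1$. There is a set $\mathcal O$ of fields, with $\mathbb P(X\in\mathcal O)=1$, such that any two elements of $\mathcal O$ with the same signature differ by a stretching. For a fractional Brownian sheet with all indices above $1/4$, the set $\mathcal O$ can be chosen so that $\mathbf S$ is injective on it.

*Proof.* Fix $\alpha\in(1/4,H)$ and an integer $N>2/\alpha$. By Proposition 6.2, the first claim follows if each $\gamma^N_{X,i}$ is almost surely injective. By symmetry, we treat $i=1$.

*Step 1: a conditionally Gaussian projection.* Let $y(t)=X^1(1,t,1,\dots,1)$. For a regular field and $0\le l<N$, put
$$
z_l(s)=\int_{\{r_1\le s\}}y(r_2)^l\,\partial X^1(\mathbf r)\,d\mathbf r.
$$
Write each factor $y(r_2)$ as an integral of $\partial X^1$, and partition the domain as in Lemma 6.1. This shows that $z(s)\in\mathbb R^N$ is a fixed linear function of $\gamma^N_{X,1}(s)$. We use that linear function to define $z$ for the Gaussian field. Then $z$ is $\alpha$-Hölder, and it is the almost sure limit of the paths $z^M$ built from $X^{(M)}$.

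Let $\pi(x)=\sum_{l<N}c_lx^l$ be a nonzero polynomial. For $s<s'$,
$$
\sum_lc_l\big(z_l^M(s')-z_l^M(s)\big)=X^1[f_M\otimes g_M\otimes1\otimes\dots\otimes1],\tag{6.1}
$$
where $f_M=\mathsf P_M1_{[s,s']}$ and $g_M=\mathsf P_M\pi(y^{(M)})$. The function $g_M$ depends only on $y$. Conditionally on $y$, each $z^M$ is therefore a Gaussian process, and so is $z$. The conditional covariances converge.

*Step 2: nondegeneracy.* Let $\hat1$ be the Fourier transform of $1_{[0,1]}$, and set
$$
\tilde\psi(\xi_1,\xi_2)=\int\psi(\xi)\prod_{i>2}|\hat1(\xi_i)|^2\,d\xi_i.
$$
This function is positive almost everywhere, and at most $Cm(\xi_1)m(\xi_2)$.

With $g_M$ frozen, the conditional variance of (6.1) is its squared distance from the span of the variables $X^1[1\otimes h\otimes1\otimes\dots\otimes1]$. It is thus at least
$$
\int|\hat g_M(\xi_2)|^2\Big(\min_{c\in\mathbb C}\int_1^2|\hat f_M(\xi_1)-c\,\hat1(\xi_1)|^2\,\tilde\psi(\xi_1,\xi_2)\,d\xi_1\Big)d\xi_2.
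$$
The transforms $\hat f_M$ and $\hat g_M$ converge uniformly to those of $1_{[s,s']}$ and $\pi(y)1_{[0,1]}$. The latter function is nonzero, because $y$ is continuous and almost surely nonconstant. If $(s,s')\ne(0,1)$, the analytic functions $\hat1_{[s,s']}$ and $\hat1$ are linearly independent on $[1,2]$. By Fatou's lemma, the limiting variance is then positive.

Thus the conditional covariance of $z(s')-z(s)$ is nonsingular on
$$
T=\{0\le s<s'\le1\}\setminus\{(0,1)\}.
$$
It is continuous in $(s,s')$, since $z$ is conditionally a continuous Gaussian process.

*Step 3: injectivity.* Condition on $y$. On a compact subset of $T$, the densities of $z(s')-z(s)$ are uniformly bounded. Take a $\delta$-net of this subset with $O(\delta^{-2})$ elements. If $z$ has $\alpha$-Hölder norm at most $K$ and a double point in the subset, then $|z(s')-z(s)|\le CK\delta^\alpha$ at some element of the net. This has probability $O(\delta^{\alpha N-2})$, which tends to zero.

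Exhausting $T$ and letting $K\to\infty$, we see that $z$ has no double point in $T$. Finally, $z_0(1)-z_0(0)=y(1)\ne0$ almost surely. Hence $z$, and with it $\gamma^N_{X,1}$, is injective.

*Step 4: removing the stretching.* For a fractional Brownian sheet, the edge $x(s)=X^1(1,\dots,s,\dots,1)$ in direction $i$ is a fractional Brownian motion of index $H_i$. Let $n_\delta(x;I)$ be the largest number of non-overlapping subintervals of $I$ on which the increment of $x$ has modulus at least $\delta$.

For fractional Brownian motion on $\mathbb R_+$, the count $n_1$ is superadditive in $I$, and $n_1+1$ is subadditive. On $[0,1]$, it has positive mean and is bounded by a power of a Hölder norm of $x$, hence integrable. The increments of $x$ are stationary and ergodic. Kingman's theorem thus gives $n_1(x;[0,t])/t\to c_i\in(0,\infty)$. By self-similarity,
$$
\delta^{1/H_i}n_\delta(x;[0,s])\longrightarrow c_is\qquad(\delta\to0)\tag{6.2}
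$$
in probability. Along a deterministic subsequence, (6.2) holds almost surely for all rational $s$, and then for all $s$ by monotonicity. We include this property in the definition of $\mathcal O$.

Since $n_\delta(x\circ\phi_i;[0,s])=n_\delta(x;[0,\phi_i(s)])$, a stretching between two elements of $\mathcal O$ must satisfy $c_i\phi_i(s)=c_is$. It is therefore the identity. ∎

A real-valued Brownian sheet is thus determined by its signature, whereas the signature of a real-valued Brownian motion records only its endpoint.

## 7. Concluding remarks and open problems

We have found two thresholds for controlling the signature by finitely many levels: $1/2$ under Hölder bounds alone, and $(k-1)/(2k)$ under square-root cancellation. Several questions remain.

For images, the number of levels needed lies between order $1/(4\alpha-1)$ and an exponential of this quantity, and we do not know its true growth. Theorem 3.6 always selects the lift given by dyadic interpolation. Lifts with prescribed area corrections fall under Theorem 2.4, and a finite criterion that includes them would be of interest. For $k\ge3$ and $1/4<H\le\alpha_k$, the signature of a Gaussian field exists by Theorem 5.2, but our argument does not give its almost sure factorial decay. Finally, we have not addressed whether the expected signature determines the law of a random field.
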